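\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{alphThm}{Theorem}
\renewcommand{\thealphThm}{\Alph{alphThm}}
\newtheorem{alphCor}[alphThm]{Corollary}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{recollect}[thm]{Recollections}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Catp}{\mathrm{Cat}^{\mathrm{perf}}}
\newcommand{\PrL}{\mathrm{Pr}^L_{\mathrm{st}}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\uTHH}{\underline{\mathrm{THH}}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\CAlg}{\mathrm{CAlg}}
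\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Free}{\mathrm{Free}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\CRS}{\mathrm{CRS}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\dbl}{\mathrm{dbl}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator*{\colim}{colim}

\title{Closed braids and the categorification of commutative ring spectra}
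\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every commutative ring spectrum is equivalent, as an $\EE_2$-ring, to the nonconnective algebraic K-theory of a braided monoidal stable category. This applies for instance to the sphere spectrum, to complex cobordism and to the Lubin--Tate theories.

The category is built by attaching cells while keeping track of a trace on its topological Hochschild homology. The trace has to respect operations indexed by closed braids. We define these operations on its target by showing that one can choose a point on every braided knot, continuously and compatibly with cabling. As applications, we realize maps of commutative ring spectra by fully faithful braided functors, and we express THH as K-theory with coefficients in a braided category.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

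Algebraic K-theory turns a stable category into a spectrum, and it turns a tensor product on the category into a multiplication on the spectrum. The realization problem asks which spectra, and which multiplications, arise in this way. For Grothendieck rings, questions of this kind were put forward by Khovanov \cite{Kho}. Without multiplications the answer is now complete: Ramzi--Sosnilo--Winges \cite{RSW24,RSW25} showed that every spectrum is the K-theory of a stable category.

Their work leaves open the corresponding problem for commutative ring spectra. The difficulty is that commutativity constraints on a category give its K-theory more structure than a ring spectrum has. Already a braiding gives each power $x^{\otimes n}$ an action of the braid group, and the resulting operations are not determined by the multiplication. In this paper we solve the problem for braided categories.

\subsection{The main results}

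We say ``category'' and ``operad'' for $\infty$-category and $\infty$-operad. Let $\Catp$ be the category of small idempotent-complete stable categories, and let $K$ be nonconnective K-theory. By a \emph{braided category} we mean an $\EE_2$-algebra in $\Catp$. Its K-theory is an $\EE_2$-ring.

\begin{alphThm}[cf.\ Corollary \ref{cor:main}]\label{thm:A}
For every commutative ring spectrum $R$ there is a braided category $\cC$ and an equivalence of $\EE_2$-rings $K(\cC)\simeq R$.
\end{alphThm}

For $R=\mathbb S$, $\mathrm{MU}$, $\mathrm{tmf}$, or a Lubin--Tate theory of height at least $2$, such a category cannot come from algebra. Indeed, the K-theory of a $\ZZ$-linear category is a $K(\ZZ)$-module, and so is $K(n)$-acyclic for $n\geq 2$ by Mitchell's theorem \cite{Mit}.

We build $\cC$ from the category of finite spectra by attaching free braided categories. At every stage we carry along a map $\THH(\cC)\to R$, which we use to compare $K(\cC)$ with $R$. To extend this map over the next cell we need to know all the operations on the THH of a braided category. They form an operad $\cL$ whose operations are closed braids in a solid torus, with one input for each component. Composition is cabling.

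The main task is to make this operad act on a target built from $R$. The unary part $\cK$ of $\cL$ has oriented circles as objects, and a morphism $T'\to T$ presents $T'$ as a knot braided around $T$. What we need is the following.

\begin{alphThm}[cf.\ Theorem \ref{thm:points}]\label{thm:B}
There is a functor $P$ from $\cK^{\op}$ to spaces whose restriction to the groupoid core sends an oriented circle to its underlying space.
\end{alphThm}

In other words, a point of $T$ determines a point on every knot braided around $T$, continuously and compatibly with cabling. The chosen point need not lie over the given one. The proof has two ingredients. First, $\cK$ is freely generated by the knots which are not cables. Second, the centralizers of the corresponding braids are free abelian, which forces a torsion Euler class to vanish.

Given Theorem \ref{thm:B}, the cochain algebras $R^{P(T)}$ form an $\cL$-algebra. It remains to know that maps into it extend over cells. Although THH does not preserve pushouts in general, we show in Proposition \ref{prop:cells} that it sends the cell attachments we use to pushouts of $\cL$-algebras.

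We do not claim that $\cC$ can be taken symmetric, or even $\EE_3$-monoidal. The analogue of Theorem \ref{thm:B} is false there (Remark \ref{rmk:E3}). We also do not treat $\EE_2$-rings which have no commutative refinement.

\subsection{Applications}

The construction can be restarted from its own output, and it determines the whole localizing motive of $\cC$. This gives two refinements.

\begin{alphCor}[cf.\ Corollaries \ref{cor:maps} and \ref{cor:coeff}]\label{cor:C}
The category $\cC$ of Theorem \ref{thm:A} can be chosen with the following properties.
\begin{enumerate}
\item Every map $R\to R'$ of commutative ring spectra is, as a map of $\EE_2$-rings, the K-theory of a fully faithful braided functor $\cC\to\cC'$.
\item There is an equivalence $K(\cC\otimes\cD)\simeq R\otimes\THH(\cD)$ of lax $\EE_2$-monoidal functors of $\cD\in\Catp$.
\end{enumerate}
\end{alphCor}

\subsection{Relation to other work}

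Khovanov--Tian \cite{KT} constructed a monoidal triangulated category with Grothendieck ring $\ZZ[1/2]$, and Barwick--Glasman--Hoyois--Nardin--Shah \cite{BGHNS} categorified the localization of K-theory at a set of primes. The closest results to ours are those of \cite{RSW24,RSW25}, and we use the main theorem of \cite{RSW25}. Efimov \cite{Efi} proved that every finitary localizing invariant with values in spectra has the form $K(\cC\otimes-)$. Corollary \ref{cor:C}(2) says that $\cC$ can be braided when the invariant is $R\otimes\THH$.

Several of our tools have well-known precursors. Closed braids act on traces in the skein theory of the solid torus \cite{Tur}, and covers of the circle give the power operations on the Hochschild homology of commutative rings \cite{McC}. Freeness under satellite operations, deduced from canonical decompositions, is the theme of Budney's work on splicing \cite{Bud}. Our treatment of traces rests on Hoyois--Scherotzke--Sibilla \cite{HSS}, and Lemma \ref{lem:assembly} is a form of the induced character formula of \cite{CCRY}. We filter cell attachments as in \cite{GKR}, and we control the filtration with a lemma of Hilman--Ramzi \cite{HR}.

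\subsection{Organization of the paper}

Section \ref{sec:elements} collects what we need about motives, traces and filtered categories. In \S\ref{sec:braids} we construct the operad $\cL$ and its action on THH, and we prove Theorem \ref{thm:B}. Theorem \ref{thm:A} is proved in \S\ref{sec:realization} and Corollary \ref{cor:C} in \S\ref{sec:applications}. A coherence statement about traces is deferred to Appendix \ref{app:traces}.

\section{Elements}\label{sec:elements}

\subsection{Preliminaries}

We write $\cS$ for the category of spaces and $LX=\Map(S^1,X)$.

\begin{recollect}[Motives]\label{rec:motives}
The category $\Catp$ is semiadditive and presentably symmetric monoidal, with unit $\Sp^\omega$. The functor $\Ind\colon\Catp\to\PrL$ is symmetric monoidal and preserves colimits. For a fully faithful functor $\cA\to\cB$ we write $\cB/\cA$ for its cofiber. A \emph{finitary localizing invariant} sends the sequences $\cA\to\cB\to\cB/\cA$ to cofiber sequences and preserves filtered colimits. Let $\cU\colon\Catp\to\Mot$ be the universal one. It is symmetric monoidal, and $K\simeq\mathrm{map}(\mathbf 1,\cU(-))$ \cite{BGT13,BGT14}. The main theorem of \cite{RSW25} states that $\cU$ is the Dwyer--Kan localization of $\Catp$ at the \emph{motivic equivalences}, that is, at the functors which it inverts.

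The invariant $\THH$ induces a colimit-preserving functor $\Mot\to\Sp$. Its effect on $\mathrm{map}(\mathbf 1,-)$ is the Dennis trace $K\to\THH$, which is a map of lax symmetric monoidal functors \cite{BGT14}. Let $G\colon\Sp\to\Mot$ be its right adjoint. Maps $t\colon\THH(\cC)\to R$ then correspond to maps $u\colon\cU(\cC)\to G(R)$. If $u$ is an equivalence, then by adjunction so is the composite
\[K(\cC)\longrightarrow\THH(\cC)\xrightarrow{\ t\ }R.\]
\end{recollect}

\begin{recollect}[Algebras]\label{rec:algebras}
Let $\cO$ be a small operad with underlying category $\cO_1$. Let $\cV$ be a cocomplete symmetric monoidal category whose tensor product preserves colimits in each variable. By \cite[\S\S3.1.3, 3.2.2, 3.2.3]{HA}, the category $\Alg_\cO(\cV)$ is cocomplete. The forgetful functor to $\Fun(\cO_1^\simeq,\cV)$ is conservative, preserves sifted colimits, and has a left adjoint given by
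\[\Free_\cO(V)(x)\simeq\colim_{(x_1,\dots,x_m)\to x}V(x_1)\otimes\dots\otimes V(x_m).\]
Here the colimit runs over the space of operations with output $x$ and unordered inputs. Colimit-preserving symmetric monoidal functors preserve free algebras and colimits of algebras. We abbreviate $\Free_{\EE_2}$ to $\Free$.

If $\cO$ is unital, then $\Alg_\cO(\CAlg(\Sp))\simeq\Fun(\cO_1,\CAlg(\Sp))$ by \cite[Prop.~2.4.3.9]{HA}. So every functor $\cO_1\to\CAlg(\Sp)$ determines an $\cO$-algebra in spectra, naturally in $\cO$.
\end{recollect}

\begin{recollect}[Traces]\label{rec:traces}
Let $\bX$ be a symmetric monoidal $(\infty,2)$-category. By \cite[\S2]{HSS}, an endomorphism $f$ of a dualizable object $x$ has a trace $\Tr(x,f)$ in the category $\End_\bX(\mathbf 1)$, naturally in $\bX$. The trace is functorial for pairs consisting of a map $\varphi\colon x\to y$ with a right adjoint $\varphi^R$ and a $2$-cell $\varphi f\to g\varphi$. The induced map is the composite
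\begin{equation}\label{eq:tracemap}
\Tr(x,f)\to\Tr(x,\varphi^Rg\varphi)\simeq\Tr(y,g\varphi\varphi^R)\to\Tr(y,g).
\end{equation}
For $\bX=\PrL$ the trace preserves colimits in $f$, and $\Tr(\Ind\,\cC,\id)\simeq\THH(\cC)$.
\end{recollect}

\begin{recollect}[Norms along covers]
Let $\Cov$ be the category whose objects are the homotopy types of closed $1$-manifolds equipped with an orientation, and whose morphisms are the maps which have positive degree on each component of the source. These maps are finite covers, possibly with empty fibers. Disjoint union is the coproduct in $\Cov$, and the connected objects span a subgroupoid $BS^1$ of its core.

For a symmetric monoidal category $\cV$ and a finite cover $q\colon M'\to M$, taking the tensor product over the fibers defines a functor $q_\otimes\colon\Fun(M',\cV)\to\Fun(M,\cV)$. These functors commute with base change. They make $M\mapsto\Fun(M,\cV)$ into a functor from $\Cov$ to symmetric monoidal categories, naturally in $\cV$ \cite[App.~C]{BH}.
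\end{recollect}

For $F\colon M\to\Catp$, let $\Tr_M(F)\in\Sp$ be the tensor product, over the components of $M$, of the traces of the monodromy of $\Ind\circ F$. The next result says that $\Tr_M\circ q_\otimes\simeq\Tr_{M'}$ coherently. It is proved in Appendix \ref{app:traces}.

\begin{prop}\label{prop:normtrace}
The functors $\Tr_M\colon\Fun(M,\Catp)\to\Sp$ assemble into a natural transformation of functors from $\Cov$ to symmetric monoidal categories, with constant target.
\end{prop}

\subsection{Flat filtrations}

A \emph{filtered category} is a sequence $X_0\to X_1\to\cdots$ in $\Catp$. Filtered categories are symmetric monoidal under Day convolution, with $(X\otimes Y)_w=\colim_{a+b\leq w}X_a\otimes Y_b$. Put
\[X_\infty=\colim_wX_w,\qquad \gr X=\bigoplus_w\mathrm{cofib}(X_{w-1}\to X_w),\]
where $X_{-1}=0$. The three functors $X\mapsto X_0$, $X\mapsto X_\infty$ and $X\mapsto\gr X$ are symmetric monoidal and preserve colimits.

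\begin{defn}
A filtered category $X$ is \emph{flat} if every $X_w\to X_\infty$ is fully faithful. In that case let $e_w$ be the colocalization of $\Ind X_\infty$ onto $\Ind X_w$. It preserves colimits. A map $f\colon X\to Y$ of flat filtered categories is \emph{strict} if the canonical maps $fe_w\to e_wf$ are equivalences, or equivalently if $f$ carries $\ker e_w$ into $\ker e_w$ for all $w$.
\end{defn}

For example, a constant filtered category is flat, and every map from it to a flat one is strict.

\begin{lem}\label{lem:flat}
The flat filtered categories and strict maps form a symmetric monoidal subcategory of all filtered categories. It is cocomplete, and its inclusion preserves colimits.
\end{lem}

\begin{proof}
Let $\alpha\mapsto X^\alpha$ be an $I$-indexed diagram of flat objects and strict maps, with colimit $X$. Strictness says that the inclusions $\Ind X^\alpha_w\to\Ind X^\alpha_\infty$ form a left adjoint in the $2$-category $\Fun(I,\PrL)$, and flatness says that the unit is invertible. The colimit is a $2$-functor and its cocone is $2$-natural. Hence $X$ is flat and the maps $X^\alpha\to X$ are strict. Their images generate $\Ind X_\infty$ under colimits, so a map from $X$ to a flat object is strict as soon as its restrictions to the $X^\alpha$ are. This proves the statements about colimits.

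For tensor products we use \cite[Lem.~3.2.5]{HR}, in the following form. Let $I$ be a poset with binary meets, and let $(Z_p)_{p\in I}$ be an increasing family of localizing subcategories of $Z\in\PrL$. Suppose that the colocalizations $e_p$ preserve colimits and that $e_{p\wedge q}\to e_pe_q$ is always an equivalence. Then $\colim_IZ_p\to Z$ is fully faithful.

Let $X$ and $Y$ be flat. Apply this to $Z=\Ind X_\infty\otimes\Ind Y_\infty$, the poset $I=\{(a,b):a+b\leq w\}$ and the colocalizations $e_a\otimes e_b$. We find that $X\otimes Y$ is flat, and that its $\ker e_w$ is the intersection of the kernels of the $e_a\otimes e_b$ with $a+b\leq w$. A tensor product of strict maps commutes with each $e_a\otimes e_b$, so it is strict. Finally, the unit is constant and hence flat.
\end{proof}

A fully faithful functor $i\colon\cA\to\cB$ gives a flat filtered category $\cB_i=(\cA\subseteq\cB=\cB=\cdots)$. Applying the lemma to pushouts of $\cB_i$ along maps of constant objects shows that fully faithful functors are stable under pushout. Such a pushout does not change the cofiber, so it is preserved by $\cU$. We can now put the theorem of \cite{RSW25} in the form that we need.

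\begin{lem}\label{lem:fraction}
Let $u\colon\cU(\cC)\to N$ be a morphism in $\Mot$. There is a fully faithful functor $i\colon\cC\to\cB$ and an equivalence $v\colon\cU(\cB)\simeq N$ with $v\circ\cU(i)\simeq u$.
\end{lem}

\begin{proof}
By \cite{RSW25} we may assume that $N=\cU(\cD)$ and that $u$ is a finite composite of functors and inverses of motivic equivalences. We show by induction on its length that $u\simeq\cU(w)^{-1}\cU(i)$, with $i\colon\cC\to\cB$ fully faithful and $w\colon\cD\to\cB$ a motivic equivalence. Postcomposing with the inverse of a motivic equivalence clearly preserves this form.

Suppose that we postcompose with a functor $g\colon\cD\to\cD'$. Let $\cD''$ be the category of triples $(x,d,d\to g(x))$ with $x\in\Ind(\cD)^{\omega_1}$ and $d\in\cD'$. The functor $h\colon\cD\to\cD''$, $x\mapsto(x,g(x),\id)$, is fully faithful. The projection $p\colon\cD''\to\cD'$ has the fully faithful right adjoint $s(d)=(0,d,0)$. Its kernel $\Ind(\cD)^{\omega_1}$ has zero motive by the Eilenberg swindle. So $p$ and $s$ are mutually inverse motivic equivalences, and $ph=g$ gives $\cU(h)\simeq\cU(s)\cU(g)$.

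Now let $\cB'$ be the pushout of $w$ and $h$. Then $\cB\to\cB'$ is fully faithful and $\cD''\to\cB'$ is a motivic equivalence. The composites $\cC\to\cB\to\cB'$ and $\cD'\xrightarrow{s}\cD''\to\cB'$ present $\cU(g)u$ in the required form.
\end{proof}

\section{Closed braids}\label{sec:braids}

\subsection{Definitions and constructions}

For a symmetric monoidal category $\cV$, let $\cI(\cV)\to\Cov$ be the cocartesian fibration classified by $M\mapsto\Fun(M,\cV)$. A morphism $(M',F')\to(M,F)$ consists of a cover $q\colon M'\to M$ and a map $q_\otimes F'\to F$. By \cite[Thm.~2.4.3.18]{HA}, disjoint union makes $\cI(\cV)$ symmetric monoidal. Proposition \ref{prop:normtrace} gives a symmetric monoidal functor
\[\Tr\colon\cI(\Catp)\to\Sp,\qquad (M,F)\mapsto\Tr_M(F),\]
which inverts the cocartesian edges.

Let $\bE$ be the symmetric monoidal envelope of $\EE_2$. Its objects are finite sets. A morphism $S'\to S$ is a map of sets $p$ together with a point of $\prod_{s\in S}\EE_2(p^{-1}(s))$. Writing $*$ for the one-point set and $\Br_n$ for the braid group, we put
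\[\bB=(\bE_{/*})^\simeq=\coprod_{n\geq0}\bB_n,\qquad \bB_n=\EE_2(n)_{h\Sigma_n}\simeq B\Br_n.\]

\begin{defn}
Let $\cP\subseteq\cI(\bE)$ be the full symmetric monoidal subcategory of the pairs $(M,*)$, where $*$ denotes the constant functor. The \emph{operad of closed braids} $\cL$ is the full suboperad of $\cP$ spanned by the connected manifolds. We write $\cK$ for its underlying category.
\end{defn}

Thus a morphism $M'\to M$ of $\cP$ is a cover whose fibers have been placed, continuously, as configurations of little discs in the plane. Since $\EE_2(0)$ and $\EE_2(1)$ are contractible, $\cL$ is unital and $\cK^\simeq\simeq BS^1$.

\begin{lem}\label{lem:slice}
For a circle $T$, pushing forward to $T$ gives an equivalence $\cP_{/T}\simeq\Fun(T,\bE_{/*})$. In particular $(\cP_{/S^1})^\simeq\simeq L\bB$.
\end{lem}

\begin{proof}
For a cover $q\colon M\to T$, the functor $q_\otimes(*)$ classifies $q$. Every finite cover of $T$ inherits an orientation, so our functor is essentially surjective. A map $q'_\otimes(*)\to q_\otimes(*)$ consists of a map of covers $p\colon M'\to M$ and a section of the bundle $m\mapsto\EE_2(p^{-1}(m))$ over $M$. This is the same as a morphism of $\cP$ lying over a map of covers of $T$, which gives full faithfulness.
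\end{proof}

\begin{cons}\label{cons:THH}
View a braided category $\cC$ as a symmetric monoidal functor $\bE\to\Catp$. The composite
\[\cL\longrightarrow\cI(\bE)\xrightarrow{\cI(\cC)}\cI(\Catp)\xrightarrow{\ \Tr\ }\Sp\]
is an $\cL$-algebra $\uTHH(\cC)$. Applying the same construction to diagrams of braided categories makes this a functor
\[\uTHH\colon\Alg_{\EE_2}(\Catp)\to\Alg_\cL(\Sp).\]
The underlying object in $\Fun(BS^1,\Sp)$ is $\THH(\cC)$ with its circle action, and depends only on the underlying category of $\cC$. In particular $\uTHH$ preserves filtered colimits.

The fold map makes $S^1$ a commutative algebra in $\Cov$. Hence the functor $\cV\to\cI(\cV)$ which sends an object to the constant family over $S^1$ is lax symmetric monoidal, naturally in $\cV$. For $\cV=\bE$ it restricts to a map of operads $j\colon\EE_2\to\cL$. By naturality, $j^*\uTHH(\cC)$ is the usual $\EE_2$-ring $\THH(\cC)$.
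\end{cons}

\subsection{Choosing points on knots}

This subsection proves our main geometric result.

\begin{thm}\label{thm:points}
There is a functor $P\colon\cK^{\op}\to\cS$ whose restriction to $\cK^\simeq\simeq BS^1$ is the tautological circle bundle.
\end{thm}

The morphisms of degree $1$ in $\cK$ are the equivalences. Call a morphism \emph{prime} if it has degree at least $2$ and is not a composite of two morphisms of degree at least $2$. We will deduce the theorem from the following unique factorization property.

\begin{prop}\label{prop:factor}
For every morphism of $\cK$ of degree at least $2$, the space of its factorizations into primes is contractible.
\end{prop}

By Lemma \ref{lem:slice}, a morphism of degree $n$ into $S^1$ is given by a braid $\beta\in\Br_n$ whose permutation is an $n$-cycle. We call such braids \emph{cyclic}. We will identify the factorizations of $\beta$ with $\beta$-invariant systems of curves, and show that there is a largest one.

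\begin{recollect}[Nielsen--Thurston theory]\label{rec:NT}
Regard $\Br_n$ as the mapping class group of the $n$-punctured disc. A simple closed curve is \emph{essential} if it encloses at least two punctures but not all of them. A \emph{multicurve} is a set of isotopy classes of disjoint essential curves. The \emph{canonical reduction system} $\CRS(\beta)$ is the intersection of the maximal $\beta$-invariant multicurves. On each component of its complement, the first return map of $\beta$ is periodic or pseudo-Anosov; see \cite{BLM} and \cite[Ch.~13]{FM}.

We use three further facts, for which see \cite{GW}. Let $\delta=\sigma_1\cdots\sigma_{n-1}$, so that $\delta^n$ is central.
\begin{enumerate}
\item The centralizer of a pseudo-Anosov braid is isomorphic to $\ZZ^2$.
\item A periodic braid either fixes a puncture or is conjugate to a power of $\delta$. The centralizer of $\delta$ is $\langle\delta\rangle\cong\ZZ$.
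\item Consider $m\geq2$ disjoint discs, each containing $k\geq2$ of $mk$ punctures. The stabilizer in $\Br_{mk}$ of their boundary multicurve is an extension of the group $\Br_m$ of tubular braids by the group $(\Br_k)^m$ of interior braids.
\end{enumerate}
\end{recollect}

We will repeatedly use the following remark. If two curves of a multicurve enclose a common puncture, then they are nested. If they also enclose the same number of punctures, then they are equal.

\begin{lem}\label{lem:canonical}
If $\beta$ is cyclic, then every $\beta$-invariant multicurve is contained in $\CRS(\beta)$.
\end{lem}

\begin{proof}
Suppose that a curve $c$ belongs to an invariant multicurve but not to $\CRS(\beta)$. Some maximal invariant multicurve contains both $c$ and $\CRS(\beta)$. So $c$ lies in a component $Y$ of the complement of $\CRS(\beta)$. Regard $Y$ as a sphere with one outer puncture and $h$ inner punctures. Then $c$ encloses at least two and at most $h-1$ of the inner ones. The first return map $\varphi$ of $Y$ has a power fixing $c$, so it is periodic.

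We claim that $\varphi$ permutes the inner punctures of $Y$ transitively. Given two of them, choose a puncture of the original disc in each, and a power $\beta^l$ carrying the first to the second. By the remark above, $\beta^l$ preserves the outer boundary of $Y$. So it induces a power of $\varphi$, as claimed.

Realize $\varphi$ by a finite order isometry of a complete hyperbolic metric of finite area on $Y$. Filling in the punctures and placing the outer one at infinity turns $\varphi$ into a rotation of $\mathbb C$ about $0$. Let $D\subset\mathbb C$ be the closed disc bounded by the geodesic representing $c$. The translates of this geodesic are disjoint or equal. So if a power $g$ of $\varphi$ satisfies $gD\cap D\neq\emptyset$, then $gD$ and $D$ are nested, and hence equal since $g$ has finite order.

By transitivity, some power $g\neq1$ carries one puncture in $D$ to another. Then $gD=D$, and so $D$ contains the unique fixed point $0$ of $g$. It follows that $\varphi D$ meets $D$, and so $\varphi D=D$. Therefore $D$ contains all $h$ inner punctures, a contradiction.
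\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:factor}]
We may assume that the target is $S^1$, so that the morphism is given by a cyclic braid $\beta\in\Br_n$. Let $\mathbf n=(n_1,\dots,n_r)$ be a sequence of integers $n_i\geq2$ with product $n$. Let $\bB_{\mathbf n}$ be the space of chains $S_r\to\dots\to S_1\to S_0=*$ in $\bE$ in which all fibers of $S_i\to S_{i-1}$ have $n_i$ elements. By Lemma \ref{lem:slice}, the space of factorizations of $\beta$ with degrees $\mathbf n$ is the fiber over $\beta$ of the composition map
\[L\bB_{\mathbf n}\longrightarrow L\bB_n.\]
The intermediate manifolds are automatically connected, since they are covered by a connected one.

A \emph{nested system} of type $\mathbf n$ is a multicurve with $r-1$ levels. The $i$th level consists of $n_1\cdots n_i$ curves, each enclosing $n_{i+1}\cdots n_r$ punctures. The group $\Br_n$ acts transitively on the set $N_{\mathbf n}$ of such systems. The space
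\[\bB_{\mathbf n}\simeq\big(\EE_2(n_1)\times(\bB_{(n_2,\dots,n_r)})^{n_1}\big)_{h\Sigma_{n_1}}\]
is connected and aspherical. By Recollections \ref{rec:NT}(3) and induction on $r$, its fundamental group maps isomorphically onto the stabilizer of a nested system. Thus $\bB_{\mathbf n}\to\bB_n$ is the covering with fiber $N_{\mathbf n}$. Consequently, the space of factorizations of $\beta$ into morphisms of degree at least $2$ is the discrete set of $\beta$-invariant nested systems. Composing two adjacent factors corresponds to deleting a level.

Now consider a $\beta$-orbit of curves in $\CRS(\beta)$. Its curves enclose equally many punctures, so they bound disjoint discs. These discs contain every puncture because $\beta$ is cyclic. Any two distinct orbits are therefore strictly nested. So $\CRS(\beta)$ is itself a nested system, whose levels are the orbits. By Lemma \ref{lem:canonical}, every other invariant nested system is obtained from it by deleting levels. The factorization given by $\CRS(\beta)$ cannot be lengthened, so it consists of primes. Every other factorization has a composite factor.
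\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:points}]
Let $\Pi\subseteq\Map([1],\cK)$ be the space of primes, regarded as a graph $\Pi\rightrightarrows BS^1$. The free Segal space on this graph has space of objects $BS^1$ and space of morphisms
\[\coprod_{r\geq0}\underbrace{\Pi\times_{BS^1}\dots\times_{BS^1}\Pi}_{r};\]
see for example \cite{CH}. By Proposition \ref{prop:factor}, it is equivalent to $\cK$. Hence, to extend the tautological bundle to a functor $P$, it suffices to give a map of bundles over $\Pi$ from the target circle to the source circle.

Equivalently, we need a section of the source circle bundle over the total space of the target circle bundle. That total space parametrizes primes with a pointed target, which are the same as primes with target $S^1$. By Lemma \ref{lem:slice} it is a union of components of $L\bB$. Each has the form $BZ(\beta)$, where $Z(\beta)$ is the centralizer of a prime braid $\beta\in\Br_n$.

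Over $BZ(\beta)$, the source is an oriented circle bundle with a map of fiberwise degree $n$ to the trivial bundle. Its Euler class $e\in H^2(Z(\beta);\ZZ)$ therefore satisfies $ne=0$. Since $\beta$ is prime, $\CRS(\beta)$ is empty, and $\beta$ is pseudo-Anosov or periodic. In the first case $Z(\beta)\cong\ZZ^2$. In the second, $\beta$ is conjugate to $\delta^a$ with $a$ prime to $n$, because it is cyclic. As $\delta^n$ is central, we get $Z(\beta)\cong Z(\delta)\cong\ZZ$. In both cases $H^2(Z(\beta);\ZZ)$ is torsion-free. So $e=0$ and a section exists.
\end{proof}

\begin{rmk}\label{rmk:E3}
The theorem fails if $\EE_2$ is replaced by $\EE_k$ for $3\leq k\leq\infty$. The space $\bB_2$ then contains $\mathbb{RP}^2$. The parametrized projective lines form a family of knots of degree $2$ over the unit tangent bundle of $\mathbb{RP}^2$, which has fundamental group $\ZZ/4$. The Euler class of this family is the integral Bockstein of the surjection $\ZZ/4\to\ZZ/2$, and this is nonzero.
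\end{rmk}

\section{The realization theorem}\label{sec:realization}

\subsection{Traces on braided categories}

Fix a functor $P$ as in Theorem \ref{thm:points} and a commutative ring spectrum $R$. The functor $\cK\to\CAlg(\Sp)$, $T\mapsto R^{P(T)}$, determines an $\cL$-algebra $R^P$ by Recollections \ref{rec:algebras}. Evaluation at the base point of $S^1$ has two properties.
\begin{itemize}
\item It is a map of $\EE_2$-rings $j^*R^P=R^{S^1}\to R$.
\item It exhibits the underlying object of $R^P$ as coinduced from $R$. That is, for $V\in\Fun(BS^1,\Sp)$, equivariant maps $V\to R^P$ are the same as maps of spectra $V\to R$.
\end{itemize}

\begin{defn}
An \emph{$R$-trace} on a braided category $\cC$ is a map of $\cL$-algebras $\tau\colon\uTHH(\cC)\to R^P$. It induces a map of $\EE_2$-rings $t_\tau\colon\THH(\cC)\to R$, and we write $u_\tau\colon\cU(\cC)\to G(R)$ for the adjoint of $t_\tau$.

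A braided category $\cC$ is \emph{admissible} if, for every $\cQ\in\Catp$, the map
\[\uTHH(\cC)\sqcup\uTHH(\Free\,\cQ)\longrightarrow\uTHH(\cC\sqcup\Free\,\cQ)\]
is an equivalence. The coproducts are those of $\cL$-algebras and of braided categories.
\end{defn}

\begin{thm}\label{thm:main}
Let $\cC$ be an admissible braided category with an $R$-trace $\tau$. There is an admissible braided category $\cC'$, a fully faithful braided functor $\cC\to\cC'$, and an $R$-trace $\tau'$ on $\cC'$ extending $\tau$, such that $u_{\tau'}$ is an equivalence.
\end{thm}

The proof needs two computations. The first says that $\cL$ accounts for all of the THH of a free braided category.

\begin{prop}\label{prop:free}
For $\cQ\in\Catp$, the canonical map $\Free_\cL(\THH(\cQ))\to\uTHH(\Free\,\cQ)$ is an equivalence.
\end{prop}

The second concerns cells. Given a braided category $\cC$, an exact functor $\cA\to\cC$ and a fully faithful functor $i\colon\cA\to\cB$ in $\Catp$, form the pushout of braided categories
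\[\cC[i]=\cC\sqcup_{\Free\,\cA}\Free\,\cB.\]

\begin{prop}\label{prop:cells}
The functor $\cC\to\cC[i]$ is fully faithful. If $\cC$ is admissible, then so is $\cC[i]$, and the comparison map
\[c(i)\colon\uTHH(\cC)\sqcup_{\Free_\cL\THH(\cA)}\Free_\cL\THH(\cB)\longrightarrow\uTHH(\cC[i])\]
is an equivalence.
\end{prop}

Granting these statements, Theorem \ref{thm:A} follows at once.

\begin{cor}\label{cor:main}
There is an admissible braided category $\cC_R$ with an $R$-trace $\tau$ such that $u_\tau$ is an equivalence. In particular, $K(\cC_R)\simeq R$ as $\EE_2$-rings.
\end{cor}

\begin{proof}
The initial braided category is $\Sp^\omega=\Free(0)$. By Proposition \ref{prop:free}, $\uTHH(\Sp^\omega)$ is the initial $\cL$-algebra. So $\Sp^\omega$ is admissible and has a unique $R$-trace. Apply Theorem \ref{thm:main} to obtain $\cC_R$. The composite $K(\cC_R)\to\THH(\cC_R)\to R$ is a map of $\EE_2$-rings, and it is an equivalence by Recollections \ref{rec:motives}.
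\end{proof}

\subsection{Free algebras and cell attachments}

We begin with the THH of a colimit over a space.

\begin{lem}\label{lem:assembly}
Let $X$ be a space and let $F\colon X\to\Catp$ have colimit $\cD$. The colimit cocone induces an equivalence
\[\colim_{\gamma\in LX}\Tr_{S^1}(F\circ\gamma)\xrightarrow{\ \simeq\ }\THH(\cD).\]
\end{lem}

\begin{proof}
We pass to Ind-completions without changing notation. Then $\cD$ is also the limit of $F$, and the right adjoint of $\iota_x\colon F(x)\to\cD$ is evaluation at $x$. Writing $m_\gamma$ for the monodromy along a loop $\gamma$, we have the usual formulas
\[\colim_{x\in X}\iota_x\iota_x^R\simeq\id_\cD,\qquad\colim_{\gamma\in\Omega_xX}m_\gamma\simeq\iota_x^R\iota_x.\]
The first is induced by the counits, and the second by the mates of the equivalences $\iota_xm_\gamma\simeq\iota_x$.

Let $\mathrm{ev}\colon LX\to X$ be evaluation at the base point. We take traces in the $2$-categories $\Fun(X,\PrL)$ and $\Fun(LX,\PrL)$. By \eqref{eq:tracemap}, the cocone in the statement is the following composite in $\Fun(LX,\Sp)$:
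\[\Tr(\mathrm{ev}^*F,m)\to\mathrm{ev}^*\Tr(F,\iota^R\iota)\simeq\mathrm{ev}^*\Tr(\cD,\iota\iota^R)\to\THH(\cD).\]
The last two maps are pulled back from $X$. Traces preserve colimits of endofunctors. So, by the second formula, the first map exhibits $\Tr(F,\iota^R\iota)$ as a left Kan extension along $\mathrm{ev}$. By the first formula, the colimit of $\Tr(\cD,\iota\iota^R)$ over $X$ is $\THH(\cD)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:free}]
It suffices to evaluate at $S^1$. For $\gamma\in L\bB$ let $q\colon M_\gamma\to S^1$ be the corresponding closed braid. By Recollections \ref{rec:algebras} and Lemma \ref{lem:slice}, our map is
\[\colim_{\gamma\in L\bB}\Tr_{M_\gamma}(\cQ)\longrightarrow\THH(\Free\,\cQ).\]
It is obtained by applying $\Tr$ to the $L\bB$-indexed family of composites
\[(M_\gamma,\cQ)\to(M_\gamma,\Free\,\cQ)\to(S^1,\Free\,\cQ)\]
in $\cI(\Catp)$. Factor this family through the cocartesian edges $(M_\gamma,\cQ)\to(S^1,q_\otimes\cQ)$, which $\Tr$ inverts.

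Let $F\colon\bB\to\Catp$ send a configuration indexed by $S$ to $\cQ^{\otimes S}$, so that $\Free\,\cQ=\colim F$. By base change, $q_\otimes\cQ\simeq F\circ\gamma$, and the remaining map $q_\otimes\cQ\to\Free\,\cQ$ is the restriction of the colimit cocone along $\gamma$. We conclude by Lemma \ref{lem:assembly}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cells}]
\textbf{A filtration.} Regard $\cA$ and $\cC$ as constant filtered categories, and form the pushout of filtered $\EE_2$-algebras
\[X(i)=\cC\sqcup_{\Free\,\cA}\Free(\cB_i).\]
The maps $\cA\to\cC$ and $\cA\to\cB_i$ are strict. By Lemma \ref{lem:flat} and Recollections \ref{rec:algebras}, this pushout may be computed among flat objects and strict maps. So $X(i)$ is flat. Since $\gr\cB_i=\cA\oplus\cB/\cA$, we have
\[X(i)_0\simeq\cC,\qquad X(i)_\infty\simeq\cC[i],\qquad\gr X(i)\simeq\cC\sqcup\Free(\cB/\cA).\]
In particular $\cC\to\cC[i]$ is fully faithful. Moreover, THH is a finitary localizing invariant. So $\THH(\cC[i])$ has an exhaustive $\mathbb N$-indexed filtration, natural in $i$, whose total associated graded is $\THH(\cC\sqcup\Free(\cB/\cA))$.

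\textbf{The split case.} Assume from now on that $\cC$ is admissible. If $i$ is a summand inclusion $\cA\to\cA\oplus\cQ$, then $c(i)$ is an equivalence by admissibility and Proposition \ref{prop:free}.

\textbf{The general case.} Let $i_\bullet\colon\cA\to\cB^{(\bullet)}$ be the bar resolution of $i$ for the forgetful functor $(\Catp)_{\cA/}\to\Catp$. Thus $\cB^{(n)}=\cA^{\oplus(n+1)}\oplus\cB$, each $i_n$ is a summand inclusion, and the augmented simplicial object $\cB^{(\bullet)}\to\cB$ is split in $\Catp$. It follows that
\[|\THH(\cB^{(\bullet)})|\simeq\THH(\cB),\qquad|\THH(\cB^{(\bullet)}/\cA)|\simeq\THH(\cB/\cA),\]
where the second equivalence comes from the first by taking cofibers.

By the first equivalence, the source of $c(i)$ is the realization of the sources of the $c(i_n)$. For the targets, admissibility gives
\[\uTHH(\cC\sqcup\Free\,\cQ)\simeq\uTHH(\cC)\sqcup\Free_\cL\THH(\cQ)\]
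naturally in $\cQ$. The underlying spectrum of the right side preserves geometric realizations as a functor of $\THH(\cQ)$. So, by the second equivalence, the map $|\THH(\cC[i_\bullet])|\to\THH(\cC[i])$ is an equivalence on associated gradeds. It is therefore an equivalence. Hence $c(i)=|c(i_\bullet)|$ is an equivalence.

\textbf{Admissibility.} For $\cQ\in\Catp$ we have $\cC[i]\sqcup\Free\,\cQ\simeq\cC[i']$, where $i'\colon\cA\to\cB\oplus\cQ$. The source of $c(i')$ is the coproduct of the source of $c(i)$ with $\Free_\cL\THH(\cQ)$. Since $c(i)$ and $c(i')$ are equivalences, $\cC[i]$ is admissible.
\end{proof}

We can now assemble the category.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We construct admissible braided categories $\cC_n$ with compatible $R$-traces $\tau_n$, starting from $(\cC_0,\tau_0)=(\cC,\tau)$.

Given $(\cC_n,\tau_n)$, Lemma \ref{lem:fraction} provides a fully faithful functor $i_n\colon\cC_n\to\cB_n$ and an equivalence $v_n\colon\cU(\cB_n)\simeq G(R)$ extending $u_{\tau_n}$. By adjunction, $v_n$ is a map $\THH(\cB_n)\to R$ extending $t_{\tau_n}$. By coinduction, this is an equivariant map $s_n\colon\THH(\cB_n)\to R^P$ extending the map underlying $\tau_n$.

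Put $\cC_{n+1}=\cC_n[i_n]$, where the attaching functor is the identity of $\cC_n$. By Proposition \ref{prop:cells}, the category $\cC_{n+1}$ is admissible, the functor $\cC_n\to\cC_{n+1}$ is fully faithful, and $\tau_n$ and $s_n$ glue to an $R$-trace $\tau_{n+1}$.

Let $\cC'=\colim_n\cC_n$. Since $\uTHH$ preserves filtered colimits, $\cC'$ is admissible and the $\tau_n$ define an $R$-trace $\tau'$ on it. The functor $\cC\to\cC'$ is fully faithful. The underlying category of $\cC'$ is the colimit of the interleaved sequence
\[\cC_0\to\cB_0\to\cC_1\to\cB_1\to\cdots,\]
so $\cU(\cC')\simeq\colim_n\cU(\cB_n)$. By construction, the restriction of $u_{\tau'}$ to each $\cU(\cB_n)$ is the equivalence $v_n$. Hence $u_{\tau'}$ is an equivalence.
\end{proof}

\section{Applications}\label{sec:applications}

Throughout, $\cC_R$ and $\tau$ are as in Corollary \ref{cor:main}.

\subsection{Realizing ring maps}

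\begin{cor}\label{cor:maps}
For every map $f\colon R\to R'$ of commutative ring spectra there is a fully faithful braided functor $\cC_R\to\cC'$ whose K-theory is equivalent to $f$ as a map of $\EE_2$-rings.
\end{cor}

\begin{proof}
Composing $\tau$ with $R^P\to(R')^P$ gives an $R'$-trace on the admissible category $\cC_R$. Theorem \ref{thm:main} extends it to a trace on some $\cC'$ which induces an equivalence $K(\cC')\simeq R'$. The restriction of this equivalence to $K(\cC_R)\simeq R$ is $f$.
\end{proof}

\subsection{THH as K-theory with braided coefficients}

\begin{cor}\label{cor:coeff}
For every $\cD\in\Catp$, the composite
\[K(\cC_R\otimes\cD)\longrightarrow\THH(\cC_R)\otimes\THH(\cD)\xrightarrow{t_\tau\otimes\id}R\otimes\THH(\cD)\]
is an equivalence. It is a transformation of lax $\EE_2$-monoidal functors of $\cD$.
\end{cor}

\begin{proof}
The second statement holds because $t_\tau$ is a map of $\EE_2$-rings. For the first, Efimov \cite[Thm.~0.1]{Efi} proved that $\Mot$ is rigid. A colimit-preserving symmetric monoidal functor between rigid categories has a right adjoint which preserves colimits and satisfies the projection formula; see \cite[Ch.~1, \S9]{GR} and \cite{Ram}. Applying this to $\THH\colon\Mot\to\Sp$ shows that the adjoint
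\[\cU(\cC_R\otimes\cD)\simeq G(R)\otimes\cU(\cD)\longrightarrow G(R\otimes\THH(\cD))\]
of $t_\tau\otimes\id$ is an equivalence. We conclude by Recollections \ref{rec:motives}.
\end{proof}

\appendix

\section{Traces and norms along covers of circles}\label{app:traces}

The following argument extends the proof of the $S^1$-invariance of traces in \cite[Thm.~2.14]{HSS} from rotations to all finite covers.

\begin{proof}[Proof of Proposition \ref{prop:normtrace}]
We first work with spaces. For a symmetric monoidal category $\cV$, let $\cV^{\dbl}$ be its space of dualizable objects. For $M\in\Cov$, the product of the traces of the monodromies is a map
\[\mathrm{tr}_M\colon\Map(M,\cV^{\dbl})\longrightarrow\End_\cV(\mathbf 1),\]
natural in $\cV$. Let $N(M)$ be the space of all natural transformations between these two functors of $\cV$. Precomposition with the norms $q_\otimes$ makes $N$ a functor $\Cov^{\op}\to\cS$.

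By the one-dimensional cobordism hypothesis \cite[Thm.~2.4.18]{Lur}, \cite{Har}, the functor $\cV\mapsto\Map(M,\cV^{\dbl})$ is corepresented by the category of oriented $1$-bordisms equipped with a map to $M$. By the Yoneda lemma, $N(M)$ is therefore the space of closed oriented $1$-manifolds over $M$:
\[N(M)\simeq\coprod_{m\geq0}\big(((LM)_{hS^1})^m\big)_{h\Sigma_m}.\]
The point $\mathrm{tr}_M$ corresponds to the identity of $M$. The loops of degree one in a circle form an $S^1$-torsor, so the component $N_0(M)$ of $\mathrm{tr}_M$ is contractible.

In any ordinary symmetric monoidal category, traces are multiplicative, and the trace of $f\otimes\id\otimes\dots\otimes\id$ followed by a cyclic permutation is the trace of $f$. Applied in the homotopy category of the universal example, this shows that $\mathrm{tr}_M\circ q_\otimes$ lies in $N_0(M')$ for every cover $q\colon M'\to M$. So $N_0$ is a subfunctor of $N$ with contractible values, and its limit is contractible. A point of this limit makes $\mathrm{tr}_M$ natural in $M$.

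Both functors of $\cV$ preserve finite products, and the category of symmetric monoidal categories is semiadditive. So the transformation lifts uniquely to one of commutative monoids \cite[Cor.~2.5]{GGN}.

We now pass to categories, enlarging the universe as needed. Let $\bX=\PrL$, and let $\bX^{\mathrm{dual}}$ be the category of its dualizable objects and the maps between them which have right adjoints in $\bX$. Taking lax diagrams of shape $[n]$ in $\bX$ gives a simplicial symmetric monoidal category $\cV_\bullet$ with natural equivalences
\[\cV_n^{\dbl}\simeq\Map([n],\bX^{\mathrm{dual}}),\qquad\End_{\cV_n}(\mathbf 1)\simeq\Map([n],\Sp).\]
The trace functor of Recollections \ref{rec:traces} is defined by taking traces in each $\cV_n$; see \cite[\S2]{HSS} and \cite[\S2]{CCRY}. Applying the transformation above to $\cV_\bullet$ gives maps of commutative monoids
\[\Map([n],\Fun(M,\bX^{\mathrm{dual}}))\longrightarrow\Map([n],\Sp),\]
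natural in $[n]$ and in $M$. These are symmetric monoidal functors $\Fun(M,\bX^{\mathrm{dual}})\to\Sp$, natural in $M$. Precomposing with the symmetric monoidal functor $\Ind\colon\Catp\to\bX^{\mathrm{dual}}$ completes the proof.
\end{proof}

\end{document}
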